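\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm,geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\RR{\mathbb{R}}
\def\ZZ{\mathbb{Z}}
\def\TT{\mathbb{T}}
\def\DD{\mathbb{D}}
\def\EE{\mathbb{E}}
\def\cB{\mathcal{B}}
\def\cC{\mathcal{C}}
\def\cF{\mathcal{F}}
\def\cG{\mathcal{G}}
\def\fm{\mathfrak{m}}
\def\e{\varepsilon}
\def\vol{{\rm vol}}
\def\Lip{{\rm Lip}}
\def\PH{{\rm PH}}
\def\supp{{\rm supp}\,}

\begin{document}

\title{Physical measures and equidistribution of strong unstable leaves for typical partially hyperbolic diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
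Let $f_0$ be a $C^\infty$ diffeomorphism of a closed manifold with a dominated splitting $E^{cs}\oplus E^{uu}$, where $E^{uu}$ is uniformly expanded. Nothing is assumed about the dimension of $E^{cs}$ or the dynamics along it. We show that almost every member of an explicit family of $C^\infty$-small perturbations of $f_0$ has finitely many ergodic $u$-Gibbs measures. All of them are physical, they are exponentially mixing up to a period, and their basins cover almost every point of every strong unstable leaf. In particular, the finiteness of physical measures conjectured by Palis holds on a $C^r$-dense set of partially hyperbolic diffeomorphisms, in every dimension and for every $1\le r\le\infty$.

As an application, the strong unstable foliation of a typical transitive Anosov diffeomorphism is minimal, carries a unique $u$-Gibbs measure, and equidistributes exponentially fast, whatever the dimension of the weak unstable subbundle.
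\end{abstract}

\section{Introduction}

This paper is about the way in which strong unstable leaves fill the ambient manifold. For an Anosov diffeomorphism of $\TT^d$ with an absolutely dominated splitting $E^s\oplus E^{wu}\oplus E^{uu}$, one case is well understood: the case when $E^s\oplus E^{uu}$ is integrable. Gogolev and Shi~\cite{GS}, extending the three-dimensional work of Gan and Shi~\cite{GaS}, proved that the conjugacy to the linear part then straightens the strong foliation. If the linear part is irreducible, the strong leaves become dense at a polynomial speed, and this drives their proof of spectral rigidity. But joint integrability is exceptional. Without it the strong foliation has no linear model, and even the density of its leaves is in question.

That question was raised by Gogolev~\cite{Go} in connection with the smooth conjugacy problem. On numerical grounds, Gogolev, Maimon and Kolmogorov~\cite{GMK} conjectured that near a certain automorphism of $\TT^3$ the strong unstable foliation is minimal and has a unique $u$-Gibbs measure. There has been much progress when the center is one-dimensional. Katz~\cite{Ka}, Eskin, Potrie and Zhang~\cite{EPZ}, and Alvarez, Leguil, Obata and Santiago~\cite{ALOS} obtained the SRB property of $u$-Gibbs measures from various forms of non-integrability. Avila, Crovisier and Wilkinson~\cite{ACW} gave criteria for robust minimality. Minimality has been announced on $\TT^3$, and for an open and dense set of transitive Anosov diffeomorphisms with one-dimensional center; see the introduction of~\cite{ALOS}. See also~\cite{COP} for skew products on $\TT^4$. In any dimension, Brown, Eskin, Filip and Rodriguez Hertz~\cite{BEFR} obtain extra invariance for measures which satisfy a quantitative non-integrability condition.

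Outside the Anosov class, the same question underlies the conjecture of Palis~\cite{Pa} that a dense set of systems has finitely many physical measures, whose basins cover almost every point. Indeed, physical measures of partially hyperbolic diffeomorphisms are $u$-Gibbs. Finiteness is known under hypotheses on the center exponents~\cite{BV,ABV}, see~\cite{CM,COSY} for recent work in this direction, and for certain systems with one-dimensional center~\cite{VY}. If the center splits into dominated line bundles, then SRB measures exist~\cite{CY,CYZ,CMY}, but they need not be physical. With one-dimensional center, the minimal invariant strong unstable laminations are finite in number for a $C^1$-open and dense set~\cite{CPS}. The closest predecessor of our work is the theorem of Tsujii~\cite{Ts}, who proved finiteness of physical measures for generic partially hyperbolic endomorphisms of surfaces, with no hypothesis on the center exponent.

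Here we answer both questions for typical smooth diffeomorphisms. The center may have any dimension. We use no bunching, no dynamical coherence, no domination inside the center, and no information on Lyapunov exponents.

\subsection{The setting and finiteness of physical measures}\label{subsec:setting}

Let $M$ be a closed connected manifold. Denote by $\PH^r(M)$ the set of $C^r$ diffeomorphisms which admit a dominated splitting
$$
TM=E^{cs}\oplus E^{uu},\qquad p=\dim E^{uu}\ge1,
$$
with $E^{uu}$ uniformly expanded. Let $\cF^{uu}$ be the foliation tangent to $E^{uu}$. An invariant probability measure is {\it $u$-Gibbs} if its conditional measures along $\cF^{uu}$ are absolutely continuous. The {\it basin} of an invariant probability measure $\mu$ is the set of points $x$ whose empirical measures $\frac1n\sum_{k<n}\delta_{f^kx}$ converge to $\mu$. The measure is {\it physical} if its basin has positive volume.

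We now describe the perturbations. Fix $f_0\in\PH^\infty(M)$. By~\cite{Gou} there is a smooth Riemannian metric for which, at every point, the conorm of $Df_0|_{E^{uu}}$ is larger than $1$ and larger than the norm of the map induced on $TM/E^{uu}$. By Nash's theorem we may assume that $M$ is isometrically embedded in some $\RR^L$. Let $\Pi$ be the nearest point projection from a tubular neighborhood onto $M$. Unless we say otherwise, distances are Euclidean, and $\|\varphi\|=\sup|\varphi|+\Lip(\varphi)$ is the norm of the space $\Lip(M)$ of Lipschitz functions.

Rescaling a $\ZZ^L$-periodic smooth partition of unity gives, for each $j\ge1$, a partition of unity $\{\chi_{j,\alpha}\}_\alpha$ on $M$ with at most $C2^{jL}$ elements. The supports have diameter at most $2^{-j}$, each point lies in at most $C$ of them, and $\|\chi_{j,\alpha}\|_{C^k}\le C_k2^{jk}$. Fix a smooth probability density $\kappa$ supported in the unit ball of $\RR^L$. Let $\omega=(\omega_{j,\alpha})$ be independent random vectors with density $\kappa$, and put
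\begin{equation}\label{eq:family}
F_\omega=f_0+\e\sum_{j\ge1}2^{-j^2}\sum_\alpha\chi_{j,\alpha}\,\omega_{j,\alpha}\colon M\to\RR^L,
\qquad f_\omega=\Pi\circ F_\omega. \tag{$\ast$}
\end{equation}
As $\e\to0$, the maps $f_\omega$ converge to $f_0$ in the $C^\infty$ topology, uniformly in $\omega$.

\begin{theorem}\label{thm:main}
For every $f_0\in\PH^\infty(M)$ there is $\e_0>0$ such that, for every $0<\e\le\e_0$ and almost every $\omega$, the diffeomorphism $f=f_\omega$ has the following properties.
\begin{enumerate}
\item There are finitely many ergodic $u$-Gibbs measures. Their supports are pairwise disjoint, and each of them is physical. The union of their basins has full volume in $M$ and in every leaf of $\cF^{uu}$. The same holds for every iterate of $f$.

\item There are $m\ge1$, $C>0$ and $\theta\in(0,1)$ with the following property. Let $\mu_1,\dots,\mu_s$ be the ergodic $u$-Gibbs measures of $f^m$, and let $B_1,\dots,B_s$ be their basins for $f^m$. Then for all $\varphi\in\Lip(M)$ and $n\ge0$,
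\begin{equation}\label{eq:main}
\Big|\int\varphi\circ f^{mn}\cdot\psi\,d\eta-\sum_{i=1}^s\int\varphi\,d\mu_i\int_{B_i}\psi\,d\eta\Big|\le C\theta^n\|\varphi\|\,\|\psi\|
\end{equation}
in each of the following cases:
\begin{itemize}
\item $\eta$ is the volume of $M$ or one of the $\mu_i$, and $\psi\in\Lip(M)$;
\item $\eta$ is the volume of a leaf of $\cF^{uu}$, and $\psi$ is supported in a unit ball of this leaf and is Lipschitz for the leaf metric.
\end{itemize}
In particular, each $(f^m,\mu_i)$ is exponentially mixing.

\item The minimal sets of the foliation $\cF^{uu}$ are exactly the supports of $\mu_1,\dots,\mu_s$.
\end{enumerate}
\end{theorem}

Since $\PH^r(M)$ is open and smooth diffeomorphisms are dense in it, we obtain the following.

\begin{corollary}\label{cor:palis}
For every $1\le r\le\infty$, a $C^r$-dense set of diffeomorphisms in $\PH^r(M)$ has finitely many physical measures, whose basins cover almost every point of $M$.
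\end{corollary}

\begin{remark}
A perturbation is necessary: the product of an Anosov diffeomorphism with the identity of a circle has no physical measure. We do not prove that the conclusions hold on an open set, or that the center exponents are non-zero. Nor do we discuss the stability statements which are also part of the program in~\cite{Pa}.
\end{remark}

\subsection{The results for Anosov diffeomorphisms}

Let $\mathcal A^r(M)$ be the set of transitive $C^r$ Anosov diffeomorphisms with a dominated splitting $E^s\oplus E^{wu}\oplus E^{uu}$, where $E^u=E^{wu}\oplus E^{uu}$ and $\dim E^{uu}=p$. Denote by $\mu_f$ the SRB measure of such a diffeomorphism.

\begin{theorem}\label{thm:anosov}
Let $f_0\in\mathcal A^\infty(M)$ and let $\e>0$ be small. For almost every $\omega$, the diffeomorphism $f=f_\omega$ satisfies the following.
\begin{enumerate}
\item The only $u$-Gibbs measure is $\mu_f$, and \eqref{eq:main} holds with $m=s=1$. Thus the iterates of every strong unstable disk equidistribute to $\mu_f$ exponentially fast.
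\item The foliation $\cF^{uu}$ is minimal. Moreover, there is $\tau>0$ such that, for all large $R$, every ball of radius $R$ in every leaf of $\cF^{uu}$ is $R^{-\tau}$-dense in $M$.
\end{enumerate}
For every $2\le r\le\infty$, minimality of $\cF^{uu}$ and uniqueness of the $u$-Gibbs measure hold on a dense $G_\delta$ subset of $\mathcal A^r(M)$.
\end{theorem}

\begin{remark}
So the polynomial density which~\cite{GS} derives from joint integrability and irreducibility also holds for typical diffeomorphisms, where it needs neither. The conjectures of~\cite{GMK} concern {\it all} analytic maps near one automorphism of $\TT^3$. Theorem~\ref{thm:anosov} gives their conclusions for {\it typical} smooth maps, in all dimensions.
\end{remark}

\subsection{The idea of the proof}

We write the operator $\varphi\mapsto\varphi\circ f^b$, for a fixed large $b$, as $S_r+H_r$, where $S_r$ includes a random kick of size $r$. The operator $S_r$ is smoothing, so the task is to show that the powers of $H_r$ decay when integrated over unstable disks.

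The $N$-th moment, in $\omega$, of such an integral is an integral over $N$ orbits. Suppose that one of the orbits visits a small ball which is not visited at any other moment. There the fine-scale part of \eqref{eq:family} acts as independent noise. This noise hides a much smaller kick, so the two terms of $H_r$ nearly cancel. Expansion along $E^{uu}$ guarantees that most visits are of this kind, outside an exponentially small set. Large moments let us treat all disks at once. This gives decay only up to a time which depends on $r$, and an induction on scales removes the restriction.

That only self-intersecting paths contribute to a moment is the principle of the moment method for random matrices~\cite{FK}; Gossart~\cite{Gos} studied traces of partially expanding maps with a random roof function. Perturbing an orbit at points where it does not recur is central in the work of Kaloshin and Hunt~\cite{KH}. We borrow from Tsujii~\cite{Ts} the use of many orbits and many parameters to beat a union bound over the phase space. Obtaining exponential mixing from cancellations at high frequency goes back to Dolgopyat~\cite{D}.

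\section{Preliminaries}\label{sec:prelim}

Let $\cG$ be the set of all maps $\Pi\circ(F_\omega+\xi)$, where $\e\le\e_0$, $\omega$ is arbitrary, and $\xi\in\RR^L$ satisfies $|\xi|\le\e_0$. Choose $\lambda>1$, a narrow closed cone field $\cC$ around the strong unstable bundle of $f_0$, and then $\e_0\in(0,1)$, so that every $g\in\cG$ has these properties:
\begin{itemize}
\item $g$ is a diffeomorphism and $Dg$ maps $\cC$ strictly into itself;
\item on every $p$-plane $P\subset\cC$, the conorm of $Dg$ is at least $\lambda$, and at least the norm of the map induced on $TM/P$.
\end{itemize}
Then $\cG\subset\PH^\infty(M)$, and the strong unstable bundles lie in $\cC$. Fix $0<\e\le\e_0$, and write $F=F_\omega$, $f=f_\omega$. Fix also an integer $b$ with
\begin{equation}\label{eq:b}
\lambda^{b/8}\ge8^{p+L+2}.
\end{equation}

For $r>0$ let $\kappa_r(\xi)=r^{-L}\kappa(\xi/r)$. For $r\le\e_0$ define
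$$
T\varphi=\varphi\circ f,\qquad
T_r\varphi(x)=\int\varphi\big(\Pi(F(x)+\xi)\big)\kappa_r(\xi)\,d\xi,
$$
$$
S_r=T^{b-1}T_r,\qquad H_r=T^b-S_r=T^{b-1}(T-T_r).
$$
We have $\sup|H_r\varphi|\le2\sup|\varphi|$, and $\|H_r\varphi\|\le\Lambda\|\varphi\|$ for a constant $\Lambda\ge1$ independent of $\omega$ and $r$. Fix an integer $q\ge1$ with $8^{q+1}\ge4\Lambda$.

Let $\DD$ be the closed unit ball of $\RR^p$, and let $K$ be a large integer. A smooth map $\gamma\colon\DD\to M$ is an {\it admissible disk} if it is tangent to $\cC$, the conorm of $D\gamma$ is at least $1/K$, and its derivatives of orders $1,\dots,q+1$ are bounded by $K$. Note that this class does not depend on $\omega$. Define the {\it weak norm}
$$
|\varphi|_u=\sup\Big|\int\varphi(\gamma(t))\,w(t)\,dt\Big|,
$$
where the supremum is over admissible disks $\gamma$ and Lipschitz functions $w$ supported in $\frac12\DD$ with $\|w\|\le1$. Clearly $|\varphi|_u\le C\sup|\varphi|$.

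Until Section~\ref{sec:physical} the integer $K$ is fixed. Constants denoted by $C$ may depend on $K$ and on the choices above, but on nothing else unless we say so.

\begin{lemma}\label{lem:smoothing}
If $K$ is large enough, then for all $\varphi,\psi\in\Lip(M)$ and $r\le\e_0$,
$$
\Big|\int\varphi\psi\,d\vol\Big|\le C\|\psi\|\,|\varphi|_u
\qquad\text{and}\qquad
\|S_r\varphi\|_{C^2}\le Cr^{-L-3}|\varphi|_u.
$$
\end{lemma}

\begin{proof}
Take finitely many smooth charts $\DD\times\DD'\to M$, where $\DD'$ is a ball of complementary dimension, whose horizontal disks are tangent to $\cC$. Choose them so that the interiors of the images of $\frac12\DD\times\DD'$ cover $M$. The horizontal disks are admissible when $K$ is large. A partition of unity and Fubini's theorem give the first inequality.

Integrating along the fibers of $\Pi$, we can write
$$
T_r\varphi(x)=\int\varphi(\Pi z)\,\kappa_r(z-F(x))\,dz=\int_M\varphi(y)\,k_r(x,y)\,d\vol(y),
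$$
where $k_r$ is smooth and $\|k_r\|_{C^3}\le Cr^{-L-3}$. Apply the first inequality to the $x$-derivatives of $k_r$ of order at most two. Since $T^{b-1}$ is bounded on $C^2(M)$, the second inequality follows.
\end{proof}

Next we record the usual bounds on geometry and distortion. Let $\gamma$ be admissible and let $g_0,g_1,\ldots\in\cG$. Put $\gamma_n=g_{n-1}\circ\dots\circ g_0\circ\gamma$. Let $d_n$ be the length metric on $\DD$ induced by the immersion $\gamma_n$, and let $B_n(t,\cdot)$ denote its open balls. Then $d_{n+1}\ge\lambda d_n$. We write $|E|$ for the Lebesgue measure of $E\subset\DD$.

\begin{lemma}\label{lem:geometry}
There is $\delta_0\in(0,1)$, independent of $\gamma$ and of the sequence $(g_n)$, such that for all $n\ge0$ and $t\in\frac34\DD$:
\begin{enumerate}
\item $|\gamma_n(v)-\gamma_n(v')|\ge\lambda^{-1/2}d_n(v,v')$ for all $v,v'\in B_n(t,3\delta_0)$;
\item if $E\subset B_n(t,3\delta_0)$ has $d_n$-diameter at most $\varrho$, then $|E|\le C\varrho\,|B_n(t,\delta_0)|$.
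\end{enumerate}
\end{lemma}

\begin{proof}
Let ${\rm II}_n$ be the second fundamental form of $\gamma_n$ in $M$. The vector ${\rm II}_{n+1}(Dg_nv,Dg_nv')$ is the normal component of $Dg_n{\rm II}_n(v,v')+\nabla Dg_n(v,v')$. By the choice of $\cC$ this gives $\|{\rm II}_{n+1}\|\le\lambda^{-1}\|{\rm II}_n\|+C$. So the immersions $\gamma_n$ have uniformly bounded curvature in $M$, and hence in $\RR^L$. Also $d_n(t,\partial\DD)\ge1/(4K)$. For small $\delta_0$ the image of $B_n(t,3\delta_0)$ is therefore an almost flat embedded disk. This proves the first item, and also the second with $|\cdot|$ replaced by the volume induced by $\gamma_n$.

By the curvature bound, the logarithm of the Jacobian of $g_k$ along $\gamma_k$ is $C$-Lipschitz for $d_k$. Since $d_k\le\lambda^{k-n}d_n$, the logarithm of the Jacobian of $\gamma_n$ is $C$-Lipschitz for $d_n$. Thus on $B_n(t,3\delta_0)$ the two volumes are proportional up to a bounded factor.
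\end{proof}

The following facts are classical. See~\cite{PS} and~\cite[Section~11.2]{BDV} for the first three items, also~\cite{CYZ} for the second, and~\cite{BP} for the last.

\begin{lemma}\label{lem:gibbs}
Let $f\in\PH^2(M)$.
\begin{enumerate}
\item Almost all ergodic components of a $u$-Gibbs measure are $u$-Gibbs. In a foliation box of $\cF^{uu}$, the conditional measures of a $u$-Gibbs measure have positive densities with uniformly Lipschitz logarithms. In particular, its support is a union of leaves.
\item If $\nu$ is an absolutely continuous probability measure on a leaf, then all accumulation points of $\frac1n\sum_{k<n}f^k_*\nu$ are $u$-Gibbs. So are all accumulation points of the empirical measures of $\nu$-almost every point.
\item The set of $u$-Gibbs measures is non-empty and compact, and varies upper semicontinuously with $f$ in the $C^2$ topology.
\item A Borel set has zero volume if and only if it has zero leaf volume in $\cF^{uu}(x)$ for almost every $x\in M$.
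\end{enumerate}
\end{lemma}

\section{Decay of high frequencies in finite time}\label{sec:finite}

Put $r_n=e^{-\sqrt n}$. In this section we prove the following estimate. It is the only place where randomness is used.

\begin{proposition}\label{prop:finite}
For almost every $\omega$ there is $n_*$ such that
$$
|H_{r_n}^k\varphi|_u\le e^{C\sqrt n}\,4^{-k}\|\varphi\|,
\qquad\forall n\ge n_*,\quad\forall\, 0\le k\le2n,\quad\forall\varphi\in\Lip(M).
$$
\end{proposition}

\subsection{Returns of orbits}

Let $\gamma$ be an admissible disk, and let $g_{i,l}\in\cG$ for $1\le i\le N$ and $0\le l<n$. Each $\mathbf t=(t_1,\dots,t_N)\in(\frac34\DD)^N$ defines $N$ orbits
$$
x_{i,0}=\gamma(t_i),\qquad x_{i,l+1}=g_{i,l}(x_{i,l}).
$$
Order the $J=Nn$ indices $(i,l)$, $0\le l<n$, lexicographically. We call an index $e$ a {\it $\rho$-return} if $|x_e-x_{e'}|\le\rho$ for some $e'<e$.

\begin{lemma}\label{lem:returns}
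Let $\ell\ge1$ be an integer, $\rho=\lambda^{-\ell}$ and $R>0$. The set of $\mathbf t$ for which at least $R$ indices are $\rho$-returns has Lebesgue measure at most $C^N(CJ^2\rho)^{\lceil R/\ell\rceil}$.
\end{lemma}

\begin{proof}
Among $R$ returns there are $\lceil R/\ell\rceil$ whose times $l$ are congruent modulo $\ell$. There are at most $J^{\lceil R/\ell\rceil}$ choices for these indices. Whether $(i,l)$ is a return depends only on $t_1,\dots,t_i$. So by Fubini's theorem it is enough to prove the following. Fix $i$, the points $t_1,\dots,t_{i-1}$, and times $l_1<\dots<l_h$ with gaps at least $\ell$. For $1\le a\le h$, let $E_a$ be the set of $t_i\in\frac34\DD$ for which $(i,l_1),\dots,(i,l_a)$ are returns. Then $|E_h|\le C(CJ\rho)^h$.

We use the metrics $d_l$ associated with the $i$-th sequence of maps. Put
$$
\hat E_0=\DD,\qquad\hat E_a=\bigcup_{t\in E_a}B_{l_a+\ell}(t,\delta_0).
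$$
Choose a maximal family of disjoint balls $B_{l_a}(t,\delta_0)$ centered in $E_a$. These balls lie in $\hat E_{a-1}$: for $a\ge2$ this is because $E_a\subset E_{a-1}$ and $l_a\ge l_{a-1}+\ell$. By maximality, the concentric balls of radius $3\delta_0$ cover $\hat E_a$.

Every $v\in\hat E_a$ is at $d_{l_a}$-distance at most $\rho$ from a point of $E_a$. Hence
\begin{equation}\label{eq:near}
|x_{i,l_a}(v)-x_{e'}(v)|\le3\rho
\end{equation}
for some $e'<(i,l_a)$. The map $v\mapsto x_{e'}(v)$ is $\lambda^{-1}$-Lipschitz for $d_{l_a}$, since it is either constant or an earlier point of the same orbit. By the first item of Lemma~\ref{lem:geometry}, for a given $e'$ the solutions of \eqref{eq:near} in one of the balls of radius $3\delta_0$ form a set of $d_{l_a}$-diameter at most $6\rho/(\lambda^{-1/2}-\lambda^{-1})$. Apply the second item, and sum over $e'$ and over the balls. We get $|\hat E_a|\le CJ\rho\,|\hat E_{a-1}|$, and the lemma follows.
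\end{proof}

\subsection{The moment estimate}

For an admissible disk $\gamma$, a point $t\in\frac12\DD$ and $k\ge1$, let $\fm^k_{\gamma,t}$ be the image under $\gamma$ of the normalized Lebesgue measure on the Euclidean ball $B(t,8^{-k})$. Put $\beta=8^{-L-1}$.

\begin{lemma}\label{lem:moment}
For every $N\ge1$, the following holds for all sufficiently large $n$. Let $\sqrt n\le k\le2n$, and let $\gamma$, $t$ and a continuous function $\chi\colon M\to[0,1]$ be arbitrary but independent of $\omega$. Then the random variable
$$
X(\omega)=\int H_{r_n}^k\chi\;d\fm^k_{\gamma,t}
$$
satisfies $|\EE X^N|\le2(\beta/2)^{Nk}$.
\end{lemma}

\begin{proof}
Write $r=r_n$. Let $\sigma$ be the Dirac mass at $0\in\RR^L$ minus $\kappa_r(\xi)d\xi$. This signed measure has total variation $2$.

A {\it step} is an index $e=(i,l)$ with $1\le i\le N$ and $0\le l<kb$. It is {\it marked} if $l\equiv-1\pmod b$, so there are $Nk$ marked steps. Given $\mathbf t\in B(t,8^{-k})^N$ and a vector $\xi_e$ for each marked step, put $\xi_e=0$ for all other indices and define the array $\mathbf x=(x_{i,l})_{l\le kb}$ by
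\begin{equation}\label{eq:array}
x_{i,0}=\gamma(t_i),\qquad x_{i,l+1}=\Pi\big(F(x_{i,l})+\xi_{i,l}\big).
\end{equation}
By the definition of $H_r$,
$$
X^N=\iint\prod_{i=1}^N\chi(x_{i,kb})\;d\sigma^{\otimes Nk}(\xi)\,d\mathbf t,
$$
where $d\mathbf t$ is the normalized Lebesgue measure.

Let $j=\lceil n^{1/5}\rceil$. Call a marked step $e$ {\it isolated} if $|x_e-x_{e'}|>2^{-j}$ for every other step $e'$, marked or not. For a set $I$ of marked steps, let $\Psi_I(\mathbf x)=\prod_i\chi(x_{i,kb})$ if $I$ is exactly the set of isolated steps of $\mathbf x$, and $\Psi_I(\mathbf x)=0$ otherwise. This is a function of the array alone, and
$$
\EE X^N=\sum_IY_I,\qquad Y_I=\EE\iint\Psi_I(\mathbf x)\,d\sigma^{\otimes Nk}(\xi)\,d\mathbf t.
$$

\begin{claim}\label{clm:cancel}
We have $|Y_I|\le2^{Nk}\vartheta^{|I|}$, where $\vartheta=C\e^{-1}2^{j^2}r$.
\end{claim}

\begin{proof}[Proof of the Claim]
We condition on all $\omega_{j',\alpha}$ with $j'\ne j$, and in this proof $\omega$ stands for the remaining variables $(\omega_{j,\alpha})_\alpha$. For each $e\in I$ take an independent copy $\omega^e$ of $\omega$. Define a second array $\tilde{\mathbf x}$ by \eqref{eq:array}, except that each step $e\in I$ uses $F_{\omega^e}$ in place of $F_\omega$. We first show that for fixed $\mathbf t$ and $\xi$,
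\begin{equation}\label{eq:resample}
\EE\,\Psi_I(\mathbf x)=\EE\,\Psi_I(\tilde{\mathbf x}).
\end{equation}

Generate each array in lexicographic order, and sample a variable only when it is first needed. A step taken from the point $x$ needs exactly the labels $\alpha$ with $\chi_{j,\alpha}(x)\ne0$. At each stage, the variables not yet sampled are still independent with density $\kappa$. Say that a {\it conflict} occurs at the step $e$ if it needs a label which was needed at an earlier step $e'$, and at least one of $e,e'$ belongs to $I$.

Before the first conflict the two procedures are identical: they reuse the values sampled at earlier steps outside $I$, and sample all other needed values afresh. So we can couple them to produce the same points up to and including the point $x_e$ at which the first conflict occurs. If there is no conflict, the arrays are equal. If there is one, then both arrays contain the points $x_e,x_{e'}$, which are at distance at most $2^{-j}$. In this case some step of $I$ is not isolated, and $\Psi_I$ vanishes on both arrays. This proves \eqref{eq:resample}.

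So we may compute $Y_I$ with $\tilde{\mathbf x}$. For $x\in M$ let $\pi_x$ be the law of $F_{\omega^e}(x)$. Some label satisfies $\chi_{j,\alpha}(x)\ge1/C$. Hence $\pi_x$ is the convolution of a probability measure with $\kappa_a$, for some $a\ge\e2^{-j^2}/C$. It follows that the total variation of $\pi_x*\sigma$ is at most
$$
\|\kappa_a-\kappa_a*\kappa_r\|_{L^1}\le\|\nabla\kappa\|_{L^1}\cdot r/a\le\vartheta.
$$

Now fix $\mathbf t$, $\omega$, and the $\xi_e$ with $e\notin I$. Integrate $\Psi_I(\tilde{\mathbf x})$ over the pairs $(\omega^e,\xi_e)$, $e\in I$, one at a time, starting from the last. At each stage the integrand depends on the pair only through the vector $F_{\omega^e}(\tilde x_e)+\xi_e$, and the point $\tilde x_e$ is determined by the earlier pairs. So we are integrating against $\pi_{\tilde x_e}*\sigma$, and the supremum of the absolute value is multiplied by at most $\vartheta$. The result is at most $\vartheta^{|I|}$ in absolute value. The remaining integrations contribute a factor of at most $2^{Nk}$.
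\end{proof}

Since $j^2=o(\sqrt n)$, we have $\vartheta\le(\beta/8)^2$ for large $n$. Therefore
\begin{equation}\label{eq:many}
\sum_{|I|\ge Nk/2}|Y_I|\le4^{Nk}\vartheta^{Nk/2}\le(\beta/2)^{Nk}.
\end{equation}

For the other terms we use no cancellation. Fix all of $\omega$, and fix $\xi$ with $|\xi_e|\le r$. Continue the recursion \eqref{eq:array} to all $l<(k+1)b$, so that there are $J=N(k+1)b$ indices. For large $n$ we have $r\le2^{-j}$. Hence there is a constant $C_1$ such that, for any two steps,
$$
|x_{i,l}-x_{i',l'}|\le2^{-j}\quad\Longrightarrow\quad|x_{i,l+h}-x_{i',l'+h}|\le C_12^{-j},\quad\forall\,0\le h<b.
$$
Let $\ell$ be the largest integer with $\rho:=\lambda^{-\ell}\ge2C_12^{-j}$.

\begin{claim}\label{clm:crowded}
If fewer than $Nk/2$ marked steps are isolated, then at least $Nkb/4$ indices are $\rho$-returns.
\end{claim}

\begin{proof}[Proof of the Claim]
Call an index $e$ {\it crowded} if it has a partner $e'\ne e$ with $|x_e-x_{e'}|\le\rho/2$. If a marked step $(i,l)$ is not isolated, then $(i,l),\dots,(i,l+b-1)$ are crowded. So at least $Nkb/2$ indices are crowded.

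If a crowded index is not a return, then its partner comes later and is a return. Two such indices cannot have the same partner, because the later of the two would then be a return. Thus the number of crowded indices is at most twice the number of returns.
\end{proof}

For large $n$ we have $\ell\ge1$ and $CJ^2\rho\le\rho^{1/2}$, since $J\le3Nnb$ and $\rho\le C2^{-n^{1/5}}$. Apply Lemma~\ref{lem:returns} with $R=Nkb/4$, and recall that $d\mathbf t$ is normalized. The set of $\mathbf t$ in Claim~\ref{clm:crowded} has measure at most
$$
(C8^{pk})^N\rho^{R/(2\ell)}=(C8^{pk})^N\lambda^{-Nkb/8}.
$$
For large $n$ this constant $C$ is at most $2^k$. By \eqref{eq:b},
$$
\sum_{|I|<Nk/2}|Y_I|\le2^{Nk}\big(2\cdot8^p\lambda^{-b/8}\big)^{Nk}\le(\beta/2)^{Nk}.
$$
Together with \eqref{eq:many}, this proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:finite}]
For $k<\sqrt n$ it is enough to use $|H^k_{r_n}\varphi|_u\le C2^k\|\varphi\|$.

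For each $k$, divide the space of $q$-jets into cubes of side $(4\Lambda)^{-k}$. Sort the pairs $(\gamma,t)$, with $\gamma$ admissible and $t\in\frac12\DD$, according to the cube which contains the $q$-jet of $\gamma$ at $t$. Choose one representative in each non-empty class. There are at most $e^{Ck}$ representatives, and they do not depend on $\omega$. If $(\gamma',t')$ represents $(\gamma,t)$, then Taylor's formula and the choice of $q$ give
\begin{equation}\label{eq:net}
|\gamma(t+v)-\gamma'(t'+v)|\le C(4\Lambda)^{-k},\qquad\forall\,|v|\le8^{-k}.
\end{equation}

Consider the inequalities
\begin{equation}\label{eq:event}
\Big|\int H_{r_n}^k\chi_{3k,\alpha}\;d\fm^k_{\gamma',t'}\Big|\le\beta^k
\end{equation}
for all representatives $(\gamma',t')$ and all $\alpha$. For given $n$ and $k$ there are at most $e^{C_2k}$ of them, where $C_2$ is a constant. Choose an even $N$ with $2^N\ge e^{C_2+1}$. Let $n$ be large and $\sqrt n\le k\le2n$. By Lemma~\ref{lem:moment} and Markov's inequality, each inequality \eqref{eq:event} fails with probability at most $2\cdot2^{-Nk}$. Since $\sum_n\sum_{k\ge\sqrt n}e^{-k}<\infty$, the Borel--Cantelli lemma shows that, almost surely, all of them hold for all large $n$ and all $\sqrt n\le k\le2n$.

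Fix such $\omega$, $n$, $k$, let $\|\varphi\|\le1$, and put $G=H^k_{r_n}\varphi$. Pick $z_\alpha\in\supp\chi_{3k,\alpha}$. The function $\sum_\alpha\varphi(z_\alpha)\chi_{3k,\alpha}$ differs from $\varphi$ by at most $8^{-k}$. So for every representative,
$$
\Big|\int G\,d\fm^k_{\gamma',t'}\Big|\le2^k8^{-k}+C8^{Lk}\beta^k\le C4^{-k}.
$$
Since $\|G\|\le\Lambda^k$, by \eqref{eq:net} the same bound holds for every pair $(\gamma,t)$, with a larger $C$. Finally, let $w$ be as in the definition of the weak norm. Averaging $w$ over balls of radius $8^{-k}$ changes it by at most $8^{-k}$, and $\sup|G|\le2^k$. Hence
$$
\Big|\int G(\gamma(t))\,w(t)\,dt\Big|\le\Big|\int w(t)\Big(\int G\,d\fm^k_{\gamma,t}\Big)dt\Big|+C4^{-k}\le C4^{-k}.
$$
This completes the proof.
\end{proof}

\section{Decay for all times}\label{sec:all}

In this section we fix an $\omega$ which satisfies the conclusion of Proposition~\ref{prop:finite}. There, the kick had to shrink as the time grew. We now show that one size of kick works for all times.

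\begin{proposition}\label{prop:all}
There is $r>0$ such that $|H_r^k\varphi|_u\le2^{-k}\|\varphi\|$ for all sufficiently large $k$ and all $\varphi\in\Lip(M)$.
\end{proposition}

\begin{proof}
Let $n_1\ge n_*$ be a large integer; the constants below do not depend on it. Put $A=H_{r_{n_1}}$. Let $U(n)$ be the smallest number $U\ge1$ such that
$$
|A^k\varphi|_u\le U\,4^{-k}\|\varphi\|,\qquad\forall\,0\le k\le n,\quad\forall\varphi\in\Lip(M).
$$
Proposition~\ref{prop:finite} gives $U(n_1)\le e^{C\sqrt{n_1}}$.

\begin{claim}
For every $n\ge n_1$ we have $U(2n)\le e^{C\sqrt n}\,U(n)^2$.
\end{claim}

\begin{proof}[Proof of the Claim]
Write $A=H+D$, where $H=H_{r_n}$ and $D=S_{r_n}-S_{r_{n_1}}$. By Lemma~\ref{lem:smoothing},
\begin{equation}\label{eq:D}
\|D\varphi\|\le e^{C\sqrt n}|\varphi|_u.
\end{equation}
Let $k=k_1+k_2$ with $0\le k_1,k_2\le n$. Multiply the two identities
$$
A^{k_1}=H^{k_1}+\sum_{a=0}^{k_1-1}A^aDH^{k_1-1-a},\qquad
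A^{k_2}=H^{k_2}+\sum_{c=0}^{k_2-1}H^{k_2-1-c}DA^c.
$$
This expresses $A^k$ as a sum of at most $(n+1)^2$ terms $(A^aD)H^h(DA^c)$, where either bracket may be absent. Each term has $k$ factors, and $a,c\le n$, $h\le2n$.

We estimate such a term from right to left. The powers of $A$ are bounded from the Lipschitz norm to the weak norm by the definition of $U(n)$, and the power of $H$ by Proposition~\ref{prop:finite}. Between them, \eqref{eq:D} leads back from the weak norm to the Lipschitz norm. So each term is bounded, from the Lipschitz norm to the weak norm, by $e^{C\sqrt n}U(n)^24^{-k+2}$. The claim follows.
\end{proof}

The claim says that $\frac1{2n}\log U(2n)\le\frac1n\log U(n)+Cn^{-1/2}$. Summing a geometric series, we get $\frac1n\log U(n)\le Cn_1^{-1/2}$ for all $n$ of the form $2^in_1$. Choose $n_1$ so large that this bound is at most $\frac12\log2$. Given $k\ge n_1$, take such an $n$ with $k\le n<2k$. Then $U(n)\le2^k$, and so $|A^k\varphi|_u\le2^{-k}\|\varphi\|$.
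\end{proof}

From now on functions are complex valued. By Lemma~\ref{lem:smoothing}, $|\cdot|_u$ is a norm on $\Lip(M)$. Let $\cB$ be the completion of $\Lip(M)$ in this norm.

\begin{corollary}\label{cor:expansion}
There are a finite subset $Z$ of the unit circle, bounded operators $Q_\zeta\colon\Lip(M)\to\cB$ of finite rank, and constants $C>0$, $\theta\in(0,1)$, all depending on $f$, such that
\begin{equation}\label{eq:expansion}
\Big|\varphi\circ f^n-\sum_{\zeta\in Z}\zeta^nQ_\zeta\varphi\Big|_u\le C\theta^n\|\varphi\|,\qquad\forall n\ge0,\quad\forall\varphi\in\Lip(M).
\end{equation}
\end{corollary}

\begin{proof}
Take $r$ from Proposition~\ref{prop:all}. The series $R(z)=\sum_kz^kH_r^k$ is holomorphic in $|z|<2$, with values in the bounded operators from $\Lip(M)$ to $\cB$. By Lemma~\ref{lem:smoothing}, $S_r$ extends to a bounded operator from $\cB$ to $C^2(M)$. So $zS_rR(z)$ is a holomorphic family of compact operators on $\Lip(M)$, which vanishes at $z=0$. By the analytic Fredholm theorem~\cite[Appendix~C]{DZ}, $(1-zS_rR(z))^{-1}$ is meromorphic in $|z|<2$, and its principal parts have finite rank.

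For small $z$ we have $1-zT^b=(1-zS_rR(z))(1-zH_r)$ on $\Lip(M)$. Therefore
$$
\sum_{n\ge0}z^nT^n=R(z^b)\big(1-z^bS_rR(z^b)\big)^{-1}\sum_{l=0}^{b-1}z^lT^l.
$$
As a family of operators from $\Lip(M)$ to $\cB$, the right side is meromorphic in $|z|<2^{1/b}$, with principal parts of finite rank. On the other hand $|T^n\varphi|_u\le C\|\varphi\|$. So the left side converges for $|z|<1$, with norm at most $C/(1-|z|)$. Hence the poles in the closed unit disk lie on the unit circle and are simple. Write their principal parts as $Q_\zeta/(1-\zeta z)$, $\zeta\in Z$. After subtracting these we obtain a function which is holomorphic in a disk of radius larger than $1$. Cauchy's estimates give \eqref{eq:expansion}.
\end{proof}

\section{Physical measures: proof of Theorem \ref{thm:main}}\label{sec:physical}

Almost every $\omega$ satisfies Corollary~\ref{cor:expansion} for all large integers $K$ at once. Fix such an $\omega$. Constants may now depend on $f$.

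The leaves of $\cF^{uu}$ are smooth, with uniformly bounded geometry of every order~\cite{HPS}. So we can choose a small $\delta>0$, and then $K$, such that all the maps $t\mapsto\exp^{uu}_y(2\delta t)$ are admissible. Here $\exp^{uu}_y$ is the exponential map of the leaf, and $E^{uu}(y)$ is identified isometrically with $\RR^p$.

Call $\nu=\psi\eta$ a {\it reference measure} if $\eta$ is the volume of $M$ or a $u$-Gibbs measure of an iterate of $f$, and $\psi\in\Lip(M)$; or if $\eta$ is the volume of a leaf, and $\psi$ is a Lipschitz function supported in a unit ball of the leaf. Every reference measure satisfies
\begin{equation}\label{eq:reference}
|\nu(\varphi)|\le C\|\psi\|\,|\varphi|_u.
\end{equation}
For the volume this is Lemma~\ref{lem:smoothing}. For a leaf it follows from the choice of $K$ and a partition of unity. For $u$-Gibbs measures it follows from the case of a leaf and the first item of Lemma~\ref{lem:gibbs}. So reference measures are bounded functionals on $\cB$, and we can apply them to \eqref{eq:expansion}.

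Put $Q_\zeta=0$ for $\zeta\notin Z$. By \eqref{eq:expansion}, for all $|\zeta|=1$ and $\varphi\in\Lip(M)$,
\begin{equation}\label{eq:cesaro}
\frac1n\sum_{k<n}\zeta^{-k}\varphi\circ f^k\longrightarrow Q_\zeta\varphi\qquad\text{in }\cB.
\end{equation}

For $y\in M$, let $\nu_y$ be the probability measure on $\cF^{uu}(y)$ whose density is proportional to $\max\{\delta-d^{uu}(y,\cdot),0\}$, where $d^{uu}$ is the leaf metric. These are reference measures with uniformly bounded $\|\psi\|$, and they depend continuously on $y$ in the weak$^*$ topology.

\begin{proposition}\label{prop:basins}
The first item of Theorem~\ref{thm:main} holds for $f$.
\end{proposition}

\begin{proof}
Every iterate of $f$ also has an expansion of the form \eqref{eq:expansion}. So the argument which we give for $f$ applies to the iterates as well.

If $\mu$ is $u$-Gibbs, then $\mu(\varphi)=\mu(Q_1\varphi)$ by \eqref{eq:cesaro}. So all $u$-Gibbs measures vanish on the kernel of $Q_1$, which has finite codimension in $\Lip(M)$. Distinct ergodic measures are linearly independent. Hence there are finitely many ergodic $u$-Gibbs measures. Denote them by $\bar\mu_1,\dots,\bar\mu_h$, and their supports by $\Sigma_1,\dots,\Sigma_h$.

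Let $\nu$ be a finite absolutely continuous measure on a leaf. The averages $\frac1n\sum_{k<n}f^k_*\nu$ converge. For a compactly supported Lipschitz density this follows from \eqref{eq:cesaro}, and in general by approximation in $L^1$. By Lemma~\ref{lem:gibbs} the limit has the form $\sum_i\alpha_i(\nu)\bar\mu_i$. The coefficients $\alpha_i(\nu)$ are linear in $\nu$, lie between $0$ and the mass of $\nu$, and satisfy $\alpha_i(f_*\nu)=\alpha_i(\nu)$. Put
$$
\Phi_i(y)=\alpha_i(\nu_y).
$$

By \eqref{eq:reference} and \eqref{eq:cesaro}, for each Lipschitz $\varphi$ the function $\sum_i\bar\mu_i(\varphi)\Phi_i$ is a uniform limit of continuous functions. Since the $\bar\mu_i$ are linearly independent, each $\Phi_i$ is continuous. The conditional densities of $\bar\mu_i$ are positive, so for $\bar\mu_i$-almost every $y$ the measure $\nu_y$ is carried by the basin of $\bar\mu_i$. By continuity,
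\begin{equation}\label{eq:Phi}
\Phi_i=1\ \text{ on }\Sigma_i,\qquad\Phi_i=0\ \text{ on }\Sigma_{i'}\ \text{ for }i'\ne i.
\end{equation}
In particular, the supports are pairwise disjoint.

\begin{claim}
For every leaf $W$ and almost every $x\in W$, the sequence $\Phi_i(f^nx)$ converges.
\end{claim}

\begin{proof}[Proof of the Claim]
There is $u\in L^\infty(W)$ such that $\alpha_i(\nu)=\int u\,d\nu$ for all absolutely continuous $\nu$ on $W$. By invariance,
$$
\Phi_i(f^nx)=\int u\;d\big(f_*^{-n}\nu_{f^nx}\big).
$$
Let $D_n(x,\delta)$ be the preimage under $f^n$ of the leaf ball of radius $\delta$ centered at $f^nx$. By bounded distortion, $f_*^{-n}\nu_{f^nx}$ is at most $C$ times the normalized leaf volume of $D_n(x,\delta)$. So it is enough to show that almost every $x$ is a Lebesgue point of $u$ with respect to the sets $D_n(x,\delta)$.

If $n'\ge n$ and $D_{n'}(x',\delta)$ meets $D_n(x,\delta)$, then $D_{n'}(x',\delta)\subset D_n(x,3\delta)$. The leaf volume of $D_n(x,3\delta)$ is at most $C$ times that of $D_n(x,\delta)$, and these sets shrink to $x$. So Vitali's covering argument gives the weak $(1,1)$ maximal inequality, and with it the Lebesgue differentiation theorem.
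\end{proof}

Let $x\in W$ satisfy the claim for all $i$, and the second item of Lemma~\ref{lem:gibbs}. Each $\Phi_i$ is constant on the limit set of the forward orbit of $x$. By \eqref{eq:Phi}, this limit set contains at most one of the $\Sigma_i$. Every accumulation point of the empirical measures of $x$ is a convex combination of the $\bar\mu_i$, and is supported in the limit set. So all accumulation points are equal to one and the same $\bar\mu_i$.

Thus the basins cover almost every point of every leaf. By the last item of Lemma~\ref{lem:gibbs}, they cover almost every point of $M$. By dominated convergence, $\Phi_i(y)$ is the $\nu_y$-measure of the basin of $\bar\mu_i$. It is positive on a neighborhood of $\Sigma_i$. So this basin has positive volume, again by Lemma~\ref{lem:gibbs}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
It remains to prove the second and third items.

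Let $|\zeta|=1$ and $\zeta\notin Z$. By \eqref{eq:cesaro}, $\frac1n\sum_{k<n}\zeta^{-k}\int\varphi\circ f^k\cdot\psi\,d\bar\mu_i\to0$ for all Lipschitz $\varphi$ and $\psi$. By von Neumann's ergodic theorem, $\zeta$ is not an eigenvalue of $T$ on $L^2(\bar\mu_i)$. The eigenvalues of an ergodic transformation form a group, and we have just seen that this group is finite. So there is $m\ge1$ such that every eigenvalue of the unitary operator $T$ on $L^2(\bar\mu)$, where $\bar\mu=\sum_i\bar\mu_i$, is an $m$-th root of unity.

Let $\nu$ be a reference measure, and let $\zeta\in Z$ with $\zeta^m\ne1$. The basins of the $\bar\mu_i$ carry $\nu$. So \eqref{eq:cesaro} and dominated convergence give
$$
|\nu(Q_\zeta\varphi)|\le\lim_{n\to\infty}\frac1n\sum_{k<n}\int|\varphi|\circ f^k\,d|\nu|\le|\nu|(M)\int|\varphi|\,d\bar\mu.
$$
Thus $\varphi\mapsto\nu(Q_\zeta\varphi)$ extends to a bounded functional on $L^2(\bar\mu)$. By \eqref{eq:cesaro} it vanishes on the range of $T-\zeta$. This range is dense, because $\zeta$ is not an eigenvalue. Hence $\nu(Q_\zeta\varphi)=0$. Now \eqref{eq:expansion} and \eqref{eq:reference} yield
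$$
\Big|\nu(\varphi\circ f^{mn})-\sum_{\zeta^m=1}\nu(Q_\zeta\varphi)\Big|\le C\theta^n\|\varphi\|\,\|\psi\|.
$$
The limit of $\nu(\varphi\circ f^{mn})$ equals the limit of its Ces\`aro averages. By Proposition~\ref{prop:basins} for $f^m$, the latter is $\sum_i\nu(B_i)\mu_i(\varphi)$. This proves \eqref{eq:main}.

Finally, let $\Sigma$ be a non-empty closed union of leaves, and let $x\in\Sigma$. The probability measures $f^{mn}_*\nu_{f^{-mn}x}$ are carried by $\cF^{uu}(x)\subset\Sigma$. By \eqref{eq:main}, a subsequence of them converges to a convex combination of the $\mu_i$. So $\Sigma$ contains the support of some $\mu_i$. These supports are pairwise disjoint closed unions of leaves. Hence they are exactly the minimal sets of $\cF^{uu}$.
\end{proof}

\section{Anosov diffeomorphisms: proof of Theorem \ref{thm:anosov}}

\begin{proof}[Proof of Theorem \ref{thm:anosov}]
For small $\e$, every $f_\omega$ belongs to $\mathcal A^\infty(M)$, by structural stability and persistence of dominated splittings. Let $f=f_\omega$ satisfy Theorem~\ref{thm:main}. We use the classical properties of $\mu_f$ from~\cite{Bo}. For every iterate of $f$, the basin of $\mu_f$ has full volume. So $\mu_f$ is the only physical measure of $f^m$, and hence its only $u$-Gibbs measure. Applying \eqref{eq:main} to $\varphi\circ f^l$, $0\le l<m$, we see that it holds with $m=1$. This proves the first item.

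A ball of small radius $\varrho$ contains a two-sided Bowen ball of length at most $C\log(1/\varrho)$. By the Gibbs property, its $\mu_f$-measure is at least $\varrho^C$. So for every $z\in M$ there is a function $\varphi\ge0$ supported in $B(z,\varrho)$, with $\|\varphi\|\le C/\varrho$ and $\mu_f(\varphi)\ge\varrho^C$. By the first item, there is $n\le C\log(1/\varrho)$ such that $\nu_y(\varphi\circ f^n)>0$ for every $y\in M$. Given $x\in M$, take $y=f^{-n}x$. We find a point of $B(z,\varrho)$ in $\cF^{uu}(x)$, at leaf distance at most $\delta\sup\|Df\|^n\le\varrho^{-C}$ from $x$. This proves the second item.

Now let $2\le r\le\infty$. By what we have proved, minimality and uniqueness of the $u$-Gibbs measure hold on a dense subset of $\mathcal A^r(M)$. Fix a non-empty open set $V\subset M$. If every strong unstable leaf meets $V$, then by compactness so does every leaf ball of some fixed radius, and this persists under perturbation. Letting $V$ run over a countable base, we see that minimality is a $G_\delta$ condition. By the third item of Lemma~\ref{lem:gibbs}, the condition that the set of $u$-Gibbs measures has diameter less than $1/n$, in a fixed metric for the weak$^*$ topology, is open. So uniqueness is a $G_\delta$ condition as well. The proof is complete.
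\end{proof}

\end{document}
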